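# Orbital stability of algebraic solitons in the massive Thirring model and the derivative NLS, with the sharp exponent 1/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the algebraic solitons of the massive Thirring model are orbitally stable in $L^2$ and in $H^1$. This settles a conjecture that goes back to Klaus, Pelinovsky and Rothos (2006). The same proof gives stability of the algebraic solitons of the derivative nonlinear Schrödinger equation in the critical space $L^2$. For both equations, a solution that starts $\delta$-close to the soliton orbit stays $C\delta^{1/4}$-close for all time, and the exponent $1/4$ is optimal.

## 1. Introduction

The massive Thirring model is the nonlinear Dirac system

$$i(u_t+u_x)+v=|v|^2u,\qquad i(v_t-v_x)+u=|u|^2v,\qquad (t,x)\in\mathbb R^2. \tag{MTM}$$

Its family of exponentially decaying solitons ends, at an edge of the spectral gap, in the algebraic soliton

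$$u=\frac{2e^{-it}}{1+2ix},\qquad v=\frac{2e^{-it}}{1-2ix}.$$

The Lorentz boosts of this solution are travelling waves with profiles

$$2e^{-i(\rho_0^2-\rho_0^{-2})x/2}\left(\frac{\rho_0^{-1}}{1+i(\rho_0^2+\rho_0^{-2})x},\ \frac{\rho_0}{1-i(\rho_0^2+\rho_0^{-2})x}\right),\qquad \rho_0>0. \tag{1.1}$$

The derivative nonlinear Schrödinger equation

$$iu_t+u_{xx}+i(|u|^2u)_x=0 \tag{DNLS}$$

also has algebraic travelling waves, with profiles

$$2\sqrt c\,e^{icx/2}\frac{1-icx}{(1+icx)^2},\qquad c=4\rho_0^2>0. \tag{1.2}$$

### Previous results

For the exponentially decaying solitons of (MTM), Pelinovsky and Shimabukuro [PS] proved $H^1$ stability near the middle of the gap. Contreras, Pelinovsky and Shimabukuro [CPS] proved $L^2$ stability throughout the open gap. Asymptotic stability in weighted spaces is treated in [HLQ]. None of these results covers (1.1). Its stability was suggested by the spectral analysis in [KPR], and is stated as an open problem in [HHP] and, in 2026, in [ZHFP].

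The exponentially decaying solitons of (DNLS) are stable in $H^1$ [CO] and in $L^2$ [YFL]. For (1.2), Kwon and Wu [KW] proved a conditional $H^1$ result modulo scaling. Very recently, Shen, Wu and Yang [SWY] proved orbital stability of (1.2) in $H^1$. Their theorem is obtained by compactness and gives no rate.

### Main result

Let $\mathcal O$ be the orbit of the profile under translations and phase rotations. Write $\mathbf u$ for the unknown, $(u,v)$ or $u$.

**Theorem.** *Consider (MTM) with a profile (1.1), or (DNLS) with a profile (1.2). There are $\delta_0,C>0$, depending only on $\rho_0$, such that the following hold for $0<\delta\le\delta_0$.*

**(a)** *Let $X=L^2(\mathbb R)$ or $X=H^1(\mathbb R)$. Every solution with $\operatorname{dist}_X(\mathbf u(0),\mathcal O)\le\delta$ satisfies*
$$\sup_{t\in\mathbb R}\operatorname{dist}_X(\mathbf u(t),\mathcal O)\le C\delta^{1/4}.$$

**(b)** *There is a solution with data in $H^\infty$ such that*
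$$\operatorname{dist}_{H^1}(\mathbf u(0),\mathcal O)\le\delta,\qquad \limsup_{t\to\infty}\operatorname{dist}_{L^2}(\mathbf u(t),\mathcal O)\ge C^{-1}\delta^{1/4}.$$

For (MTM), stability itself is new, in either space. For (DNLS), the new statements are stability in $L^2$, the rate in both spaces, and its optimality.

### Method

We start from the idea of Fukaya and Hayashi [FH], developed for the double power NLS. They treat the algebraic wave and the exponentially decaying waves as one family. A variational characterization and decay bounds that hold uniformly up to the endpoint give strong convergence in the zero-mass limit. A computation that is explicit at the endpoint can then be combined with information about nearby waves.

The energy of (MTM) is indefinite, so we carry out this scheme on the Lax operator.

1. The exponentially decaying soliton $Q_\lambda$ minimizes the $L^2$ norm among potentials with Lax eigenvalue $\lambda$. We prove a coercive form of this fact that is uniform up to the endpoint $\lambda_0$ (Section 5).
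2. In the zero-mass limit, $Q_\lambda$ converges to the algebraic soliton $Q$ at the exact rate $|\lambda-\lambda_0|^{1/2}$ (Section 4).
3. The explicit fundamental matrix at the endpoint, together with step 1, confines eigenvalues near $\lambda_0$ to $|\lambda-\lambda_0|\lesssim\delta^{1/2}$. A homotopy then transfers an eigenvalue from $Q_\lambda$ to every smooth compactly supported potential near $Q$ (Section 6).

The two square roots produce the exponent $1/4$.

The use of Darboux–Bäcklund transformations for $L^2$ stability comes from [MP, CPS]. For (DNLS), the transformation and the mass identity of Section 3 are known [PSS, HKV], and [SWY] also works with an eigenvalue near $\lambda_0$, found there by a different argument. Perturbations of the embedded eigenvalue were studied in [KPR].

## 2. A common framework

We write $\|\cdot\|$ and $\operatorname{dist}$ for the $L^2$ norm and distance, and $\langle x\rangle=(1+x^2)^{1/2}$.

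### 2.1. Normal form and quoted results

For (MTM), put $J=\{1,-1\}$, $q_1(t,x)=2\bar v(4t,4x)$ and $q_{-1}(t,x)=2\bar u(4t,4x)$. Then $q=(q_j)_{j\in J}$ solves

$$i(\partial_t-j\partial_x)q_j-4q_{-j}+|q_{-j}|^2q_j=0,\qquad j=\pm1. \tag{2.1}$$

For (DNLS), put $J=\{1\}$ and $q=q_1=u\exp\big(\frac i2\int_{-\infty}^x|u|^2\big)$. Then

$$iq_t+q_{xx}+i|q|^2q_x=0. \tag{2.2}$$

These changes of variables are bi-Lipschitz on bounded subsets of $H^m$ for each integer $m\ge0$, and they map orbits to orbits. So it suffices to prove the theorem for (2.1) and (2.2).

Sums over $j$ run over $J$. Set

$$\Lambda=\{\lambda=\rho e^{i\gamma/2}:\rho>0,\ 0<\gamma<\pi\},\qquad k(\lambda)=\sum j\lambda^{2j},\qquad \beta=\sum\rho^{2j}.$$

Then $\operatorname{Im}k=\beta\sin\gamma>0$ on $\Lambda$. Let $\lambda_0=i\rho_0$, $k_0=k(\lambda_0)\in\mathbb R$ and $\beta_0=\sum\rho_0^{2j}$. In both cases $\mathcal O$ becomes the orbit of

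$$Q_j(x)=\frac{4\rho_0^{\,j}e^{-2ik_0x}}{1+4ij\beta_0x},\qquad \|Q\|^2=4\pi.$$

We use two published facts.

**(F1)** Both equations are globally well-posed in $H^m$ for integers $m\ge1$, and for each $t$ the solution map extends continuously to $L^2$. See [C, ST] for (MTM) and [BP, HKNV] for (DNLS). The mass $\|q\|^2$ is conserved, and in $H^1$ so is the momentum $\operatorname{Im}\int\bar q\cdot q_x$.

**(F2)** Equation (2.1) has a conserved, phase invariant functional on $H^1$ of the form

$$R(q)=\|q_x\|^2+\int\big(\Pi_0(q)+\Pi_1(q)\cdot q_x\big)\,dx. \tag{2.3}$$

Here $q$ is viewed as a real vector, $\Pi_0$ and $\Pi_1$ are polynomials of degrees at most $6$ and $3$, and the integrand has no constant or linear terms [PS].

A *smooth solution* means a solution in $C(\mathbb R;H^m)$ for every $m$.

### 2.2. Lax pairs

We use the Lax pairs of [M, KN] in the following form. Let $\sigma_3=\operatorname{diag}(1,-1)$ and

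$$\mathsf P(z)=\begin{pmatrix}0&z\\-\bar z&0\end{pmatrix},\qquad U_j=-ij\Big(\lambda^{2j}-\frac{|q_j|^2}4\Big)\sigma_3+\lambda^j\mathsf P(q_j),\qquad L_q=\sum U_j.$$

Each equation is the compatibility condition $\partial_tL_q-\partial_xA_q+[L_q,A_q]=0$ of the system

$$\psi_x=L_q(\lambda)\psi,\qquad \psi_t=A_q(\lambda)\psi. \tag{2.4}$$

For (2.1), $A_q=U_1-U_{-1}$. For (2.2), consider a matrix

$$A=i(-2\lambda^4+f_2\lambda^2+f_0)\sigma_3+\lambda^3\mathsf P(f_3)+\lambda\mathsf P(f_1), \tag{2.5}$$

where $f_0,f_2$ are real and tend to $0$ as $x\to-\infty$. Compatibility with $L_q$ means

$$f_3=2q,\qquad f_1=iq_x+(\tfrac12|q|^2-f_2)q,\qquad \partial_xf_2=\partial_x|q|^2,$$
$$q_t=\partial_xf_1-\tfrac i2|q|^2f_1+2if_0q,\qquad 4\partial_xf_0=\partial_t|q|^2.$$

If $q(t)\in H^\infty$, these relations force $f_2=|q|^2$ and $f_0=-\frac12\operatorname{Im}(\bar qq_x)-\frac18|q|^4$, and they then reduce to (2.2). This defines $A_q$, and shows that it is the only compatible matrix of the form (2.5).

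As $|x|\to\infty$ we have $A_q\to-i\Omega\sigma_3$, where $\Omega=\lambda^2+\lambda^{-2}$ for (2.1) and $\Omega=2\lambda^4$ for (2.2).

**Lemma 1.** *For $q\in L^2$ and $\lambda\in\Lambda$, the equation $\psi'=L_q\psi$ has unique solutions $\psi^\pm=e^{\pm ikx}n^\pm$ with $n^-(-\infty)=(1,0)$ and $n^+(+\infty)=(0,1)$.*

*The functions $n^\pm\in L^\infty$ are continuous in $(q,\lambda)$ and analytic in $\lambda$. They are uniformly bounded when $\|q\|$ is bounded and $\lambda$ lies in a compact subset of $\Lambda$.*

*If $q$ is a smooth solution, then $\Psi^\pm=e^{\pm i\Omega t}\psi^\pm$ solve (2.4), and $a(\lambda;q):=\det(\psi^-,\psi^+)$ is independent of $t$.*

*Proof.* Write $n^-=e^{i\vartheta\sigma_3}n$ with $\vartheta=\frac14\int_{-\infty}^x\sum j|q_j|^2$. Then $n_1'=V_1n_2$ and $n_2'=2ikn_2+V_2n_1$, where $V_1,V_2\in L^2$ are continuous in $(q,\lambda)$ and analytic in $\lambda$. The integral equations are

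$$n_2(x)=\int_{-\infty}^xe^{2ik(x-y)}V_2n_1\,dy,\qquad n_1(x)=1+\int_{-\infty}^xK(x,y)n_1(y)\,dy,$$

with $K(x,y)=V_2(y)\int_y^xe^{2ik(z-y)}V_1(z)\,dz$. Young's inequality gives

$$\int\sup_{x>y}|K(x,y)|\,dy\le\frac{\|V_1\|\|V_2\|}{2\operatorname{Im}k}.$$

Volterra iteration now gives existence, the bounds and the dependence on parameters. Two solutions that vanish at $-\infty$ have zero Wronskian, which gives uniqueness. The solution $\psi^+$ is treated in the same way.

Let $\psi$ solve (2.4) with $\psi(0,\cdot)=\psi^-$. Letting $x\to-\infty$ in the $t$-equation gives $e^{ikx}\psi\to(e^{-i\Omega t},0)$, so $\psi=\Psi^-$. The same argument applies to $\Psi^+$. Their Wronskian is constant because $L_q$ and $A_q$ are traceless. ∎

We call $\lambda\in\Lambda$ an *eigenvalue* of $q$ if $a(\lambda;q)=0$. Equivalently, some nonzero solution, the *eigenfunction*, tends to zero at both ends.

## 3. The mass identity and the Darboux transformation

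Fix $\lambda=\rho\nu\in\Lambda$, where $\nu=e^{i\gamma/2}$. For a nowhere vanishing $\mathbb C^2$-valued function $\psi$, define

$$d=\nu|\psi_1|^2+\bar\nu|\psi_2|^2,\qquad g=\frac d{|d|}=e^{i\Theta},\qquad b=\frac{2i\sin\gamma\,\psi_1\bar\psi_2}{|d|},$$
$$S_j=2i\rho^jg^jb,\qquad r=q-S.$$

Here $\operatorname{Re}d>0$ and $|\Theta|\le\gamma/2$.

**Lemma 2.** *If $D\psi=U_j\psi$ for a directional derivative $D$, then $4D\Theta=|r_j|^2-|q_j|^2$. If $\psi'=L_q\psi$, then*

$$4\Theta'=|r|^2-|q|^2. \tag{3.1}$$

*In particular, if $\psi$ is an eigenfunction, then*

$$\|q\|^2=4\gamma+\|r\|^2. \tag{3.2}$$

*Proof.* Put $p=\psi_1\bar\psi_2$. If $D\psi=U_j\psi$, then

$$D|\psi_1|^2=2\rho^{2j}\sin\gamma\,|\psi_1|^2+2\rho^j\operatorname{Re}(\nu^jq_j\bar p),$$
$$D|\psi_2|^2=-2\rho^{2j}\sin\gamma\,|\psi_2|^2-2\rho^j\operatorname{Re}(\nu^{-j}q_j\bar p).$$

Since $\nu^j|\psi_2|^2+\nu^{-j}|\psi_1|^2=|d|g^{-j}$, we get

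$$4D\Theta=\frac{4\sin\gamma}{|d|^2}\big(|\psi_2|^2D|\psi_1|^2-|\psi_1|^2D|\psi_2|^2\big)=|S_j|^2-2\operatorname{Re}(q_j\bar S_j).$$

The computation is additive in $U_j$, which gives (3.1). For an eigenfunction, $\Theta(\pm\infty)=\mp\gamma/2$ by Lemma 1, and (3.2) follows. ∎

On an interval where $\psi_1\psi_2\ne0$, write

$$w=-\psi_1/\psi_2=e^{-s+i\alpha},\qquad s=2y\operatorname{Im}k,\qquad \zeta_j=s+ij\gamma/2.$$

Then $\Theta=\arg\cosh(s-i\gamma/2)$ and

$$S=e^{i\alpha}\Phi_\lambda(y),\qquad \Phi_{\lambda,j}(y):=\frac{2\rho^j\sin\gamma}{\cosh(2y\operatorname{Im}k+ij\gamma/2)}. \tag{3.3}$$

If $\psi'=L_q\psi$, then

$$w'/w=-2ik+\tfrac i2\sum j|q_j|^2-\sum\lambda^j(q_j/w+\bar q_jw).$$

Insert $q=S+r$ and use $\operatorname{Im}\tanh\zeta_j=j\sin\gamma/(2|\cosh\zeta_j|^2)$. The real and imaginary parts become

$$\begin{aligned}
s'&=2\operatorname{Im}k+2\sum\rho^j\operatorname{Re}(e^{-i\alpha}r_j\cosh\zeta_j),\\
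\alpha'&=-2\operatorname{Re}k+\tfrac12\sum j(|q_j|^2-|S_j|^2)-2\sum\rho^j\operatorname{Im}(e^{-i\alpha}r_j\sinh\zeta_j).
\end{aligned} \tag{3.4}$$

Define the exponentially decaying soliton

$$Q_\lambda(x)=e^{-2ix\operatorname{Re}k}\Phi_\lambda(x),$$

and let $\mathcal O_\lambda$ be its orbit. For $q=Q_\lambda$, the functions $y=x$ and $\alpha=-2x\operatorname{Re}k$ solve (3.4), with $r=0$. The corresponding $\psi$ satisfies $\psi_1'/\psi_1\to-ik$ at $-\infty$ and $\psi_2'/\psi_2\to ik$ at $+\infty$, so it decays at both ends.

Thus $\lambda$ is an eigenvalue of $Q_\lambda$, and $\|Q_\lambda\|^2=4\gamma$. Moreover, (3.1) for $q=Q_\lambda$ expresses $\Theta$ as a function of $y$:

$$2\gamma+4\Theta=\int_y^\infty|\Phi_\lambda|^2,\qquad 2\gamma-4\Theta=\int_{-\infty}^y|\Phi_\lambda|^2. \tag{3.5}$$

**Lemma 3.** *Let $q$ be a smooth solution and let $\psi\ne0$ solve (2.4) at $\lambda\in\Lambda$. Put*

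$$\tilde q_j=g^{-2j}r_j,\qquad T(\mu)=\frac\mu\rho\,g^{-\sigma_3}-\frac\rho\mu\,g^{\sigma_3}-\mathsf P(b).$$

1. *The transform $\tilde q$ is a smooth solution. Its $H^m$ norm at time $t$, for $m\ge1$, is bounded in terms of $\|q(t)\|_{H^m}$, locally uniformly in $\lambda$.*
2. *For all $\mu\ne0$, we have $T_x+TL_q=L_{\tilde q}T$ and $T_t+TA_q=A_{\tilde q}T$.*
3. *The function $\tilde\psi=(-\bar\psi_2,\bar\psi_1)/|d|$ solves (2.4) for $\tilde q$ at $\lambda$. The transform of $\tilde q$ by $\tilde\psi$ is $q$.*

*Proof.* A direct computation gives

$$T(\lambda)=\frac{2i\sin\gamma}{|d|}\begin{pmatrix}|\psi_2|^2&-\psi_1\bar\psi_2\\-\bar\psi_1\psi_2&|\psi_1|^2\end{pmatrix},\qquad \det T(\mu)=\frac{\mu^2}{\rho^2}+\frac{\rho^2}{\mu^2}-2\cos\gamma.$$

So $\ker T(\lambda)=\mathbb C\psi$, and $\det T$ has the four simple zeros $\pm\lambda,\pm\bar\lambda$.

Suppose $D\psi=X(\lambda)\psi$, where $X$ is either $U_j$ or the matrix $A_q$ of (2.2). For $X=U_j$ this holds with $D=\frac12(\partial_x+j\partial_t)$ in case (2.1), and with $D=\partial_x$ in case (2.2). Set $\tilde X=(DT+TX)T^{-1}$.

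Like $X$, the matrix $\tilde X$ lies in $su(2)$ for real $\mu$ and satisfies $\tilde X(-\mu)=\sigma_3\tilde X(\mu)\sigma_3$. At $\mu=\lambda$ we have $(DT+TX)\psi=D(T\psi)=0$, and the columns of $\operatorname{adj}T(\lambda)$ are multiples of $\psi$. Hence $\tilde X$ has no pole at $\lambda$, and by symmetry none at the other three zeros. Its behaviour at $0$ and $\infty$ shows that it is a polynomial in the same variable $\mu^{\pm1}$ as $X$, with the same leading term.

For $X=U_j$, this gives $\tilde X=-ij\mu^{2j}\sigma_3+\mu^j\mathsf P(z)+if\sigma_3$ with $f$ real. Compare the coefficients of $\mu^{2j}$ and $\mu^{-j}$ in $\tilde XT=DT+TX$. Using Lemma 2, we find

$$z=g^{-2j}(q_j-S_j)=\tilde q_j,\qquad f=jD\Theta+\tfrac j4|q_j|^2=\tfrac j4|\tilde q_j|^2.$$

Thus $\tilde X$ is the matrix $U_j$ of $\tilde q$. This proves the $x$-identity in (2), and for (2.1) also the $t$-identity.

By (3.1), $\|r\|^2\le\|q\|^2+4\gamma$, so $b\in L^2\cap L^\infty$. The $x$-identity expresses $b_x$ and $g_x$ as polynomials in $g,b,q$ and their conjugates, which vanish when $b=q=0$. Induction gives $b,g_x,\tilde q\in H^m$, with the stated bounds.

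For (2.2), let $x\to-\infty$. Then $b\to0$, so the line $\mathbb C\psi$ tends to a coordinate axis, while $A_q$ tends to a diagonal matrix. Hence the $t$-derivative of this line tends to zero. Since $T$ is a smooth function of the line, $T_t\to0$ and $\tilde A\to-2i\mu^4\sigma_3$. So $\tilde A$ has the form (2.5).

In both cases the transformed pair is compatible, because it is gauge equivalent to $(L_q,A_q)$. Section 2.2 now gives (1) and (2).

Finally, let $\chi$ solve (2.4) with $\det(\psi,\chi)=1$. Then $T(\lambda)\chi=2i\sin\gamma\,\tilde\psi$ solves the system for $\tilde q$. Replacing $\psi$ by $\tilde\psi$ replaces $(g,b)$ by $(\bar g,-b)$, and $g^{2j}(\tilde q_j+2i\rho^jg^{-j}b)=q_j$. ∎

## 4. The zero-mass limit

From now on, implicit constants depend only on $\rho_0$ unless stated otherwise. Fix a small $R_0>0$ and put

$$\mathcal D=\{\lambda\in\Lambda:|\lambda-\lambda_0|\le R_0\},\qquad \epsilon=\pi-\gamma,\qquad \Delta=|\lambda-\lambda_0|.$$

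On the half-disc $\mathcal D$ we have $\operatorname{Im}k\asymp\cos(\gamma/2)\asymp\epsilon\lesssim\Delta$.

The next lemma is the quantitative counterpart of [FH, Theorem 1.6 and Proposition 3.5].

**Lemma 4.** *If $R_0$ is small enough, then for $\lambda\in\mathcal D$,*

$$|\Phi_\lambda(y)|\lesssim\langle y\rangle^{-1},\qquad |\Phi_\lambda'(y)|\lesssim\langle y\rangle^{-2}, \tag{4.1}$$
$$\Delta\lesssim\operatorname{dist}(Q_\lambda,\mathcal O)^2\le\|Q_\lambda-Q\|^2\lesssim\Delta. \tag{4.2}$$

*Proof.* We have $|\cosh\zeta_j|^2=\sinh^2s+\cos^2(\gamma/2)$ and $|s|\asymp\epsilon|y|$. This gives the first bound in (4.1). The second follows from

$$|\Phi_\lambda'|\lesssim\frac{\epsilon^2\cosh s}{\sinh^2s+\epsilon^2}\lesssim\frac{\epsilon^2}{s^2+\epsilon^2}.$$

Next, with $s=2x\operatorname{Im}k$, write

$$\Phi_{\lambda,j}(x)=\frac{4\rho^j\sin(\gamma/2)}{\cosh s+4ij\beta x\sin^2(\gamma/2)\,\frac{\sinh s}s}. \tag{4.3}$$

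For $|x|\le1/\Delta$, the denominator equals $1+4ij\beta_0x+O(\Delta\langle x\rangle^2)$ and has modulus $\gtrsim\langle x\rangle$. Also $|k-k_0|\lesssim\Delta$. Together with (4.1), this gives $|Q_\lambda-Q|\lesssim\min(\Delta,|x|^{-1})$ on $\mathbb R$. The upper bound in (4.2) follows.

Suppose the lower bound fails for every $R_0$. Then there are $\lambda_n\to\lambda_0$, $\theta_n$ and $x_n$ with

$$\|Q_{\lambda_n}-e^{i\theta_n}Q(\cdot-x_n)\|^2=o(\Delta_n).$$

Since $Q_{\lambda_n}\to Q$, we have $x_n\to0$ and $e^{i\theta_n}\to1$. Since $\lambda_0k'(\lambda_0)=-2\beta_0\ne0$, we may assume that $(k(\lambda_n)-k_0)/\Delta_n\to\xi_1+i\xi_2\ne0$.

Put $x=X/\Delta_n$, and multiply the $j=1$ components of the two functions by $\Delta_n^{-1}e^{2ik_0x}$. Their difference then tends to $0$ in $L^2(dX)$. By (4.3), their pointwise limits for $X\ne0$ are

$$\frac{\rho_0}{i\beta_0X}\,e^{-2i\xi_1X}\,\frac{2\xi_2X}{\sinh 2\xi_2X}\qquad\text{and}\qquad\frac{\rho_0}{i\beta_0X},$$

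where $z/\sinh z=1$ at $z=0$. These limits agree only if $\xi_1=\xi_2=0$, a contradiction. ∎

**Lemma 5.** *For $\mu\ne0$, put $Y=4\beta_0x$, $\tau=\mu/\rho_0+\rho_0/\mu$, $\sigma=\mu/\rho_0-\rho_0/\mu$ and*

$$N(x,\mu)=\frac1{\langle Y\rangle}\begin{pmatrix}\sigma-i\tau Y&-2ie^{-2ik_0x}\\-2ie^{2ik_0x}&\sigma+i\tau Y\end{pmatrix}.$$

*Then $\det N=\tau^2$, and the columns of $Ne^{-ik(\mu)x\sigma_3}$ solve $\psi'=L_Q(\mu)\psi$.*

*Proof.* The determinant follows from $\sigma^2+4=\tau^2$.

Apply Lemma 3 to the solution with data $Q_\lambda$, where $\lambda=\rho_0e^{i\gamma/2}$, and to its eigenfunction. The transform is $0$. Hence, at $t=0$, the matrix $(\operatorname{adj}T(\mu))e^{-ik(\mu)x\sigma_3}$ solves the equation with potential $Q_\lambda$.

As $\gamma\uparrow\pi$, we have locally uniformly

$$Q_\lambda\to Q,\qquad g\to\frac{1-iY}{\langle Y\rangle},\qquad b\to\frac{-2ie^{-2ik_0x}}{\langle Y\rangle}.$$

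Thus $\operatorname{adj}T\to N$, and the equation passes to the limit. ∎

## 5. Coercivity up to the endpoint

**Proposition 6.** *If $\lambda\in\mathcal D$ is an eigenvalue of $q\in L^2$, then*

$$\operatorname{dist}(q,\mathcal O_\lambda)^2\lesssim\|q\|^2-4\gamma+\epsilon.$$

*Proof.* Let $\psi$ be the eigenfunction. By (3.2), the right side equals $\eta^2:=\|r\|^2+\epsilon$. Let $c_0\in(0,1)$ be a small constant, chosen below. If $\eta^2>c_0$, the claim follows from $\|q-Q_\lambda\|^2\le2\eta^2+16\pi$. So assume $\eta^2\le c_0$, and put

$$\ell=c_0\eta^{-2}\ge1,\qquad G(x)=\Big|\int_0^x|r|\Big|.$$

By Cauchy–Schwarz, $G\le\sqrt{c_0}$ on $[-\ell,\ell]$. Also $\epsilon\ell\le1$.

The function $\Theta$ vanishes somewhere. After a translation and a phase rotation of $q$, we may therefore assume $s(0)=\alpha(0)=0$.

*The core.* Consider an interval containing $0$ and contained in $[-\ell,\ell]$, on which $\psi_1\psi_2\ne0$ and $|y(x)-x|\le\frac12\langle x\rangle$. On it $|s|\lesssim\epsilon\langle x\rangle\lesssim1$. Hence

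$$|\cosh\zeta_j|\lesssim\epsilon\langle x\rangle,\qquad |\sinh\zeta_j|\lesssim1,$$

with constants independent of $c_0$. The first equation of (3.4) gives $|y'-1|\lesssim\langle x\rangle|r|$, so

$$|y(x)-x|\le C\langle x\rangle G(x)\le C\sqrt{c_0}\,\langle x\rangle. \tag{5.1}$$

Choose $c_0$ so that $C\sqrt{c_0}\le\frac14$. Neither component of $\psi$ can vanish while $s$ stays bounded. By continuity, (5.1) holds on all of $[-\ell,\ell]$.

Since $\big\||q_j|^2-|S_j|^2\big\|_{L^1}\lesssim\eta$, the second equation of (3.4) gives

$$|\alpha(x)+2x\operatorname{Re}k|\lesssim\eta+G(x),\qquad |x|\le\ell.$$

Combining this with (3.3), (4.1) and (5.1), we obtain

$$|S(x)-Q_\lambda(x)|\lesssim\frac{\eta+G(x)}{\langle x\rangle},\qquad |x|\le\ell.$$

Hardy's inequality gives $\|G/x\|\le2\|r\|$. Therefore $\|q-Q_\lambda\|_{L^2(-\ell,\ell)}\lesssim\eta$.

*The tails.* By (5.1), $y(\ell)\ge\ell/2$. Integrating (3.1) and using (3.5) and (4.1), we get

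$$\int_\ell^\infty|q|^2=\int_\ell^\infty|r|^2+\int_{y(\ell)}^\infty|\Phi_\lambda|^2\lesssim\eta^2+\ell^{-1}\lesssim\eta^2.$$

The same bound holds on $(-\infty,-\ell)$. Finally, $\int_{|x|>\ell}|Q_\lambda|^2\lesssim\ell^{-1}\lesssim\eta^2$. ∎

## 6. The eigenvalue near the endpoint

**Proposition 7.** *If $\|q-Q\|\le\delta\le1$ and $\lambda\in\mathcal D$ is an eigenvalue of $q$, then $\Delta\lesssim\delta^{1/2}$.*

*Proof.* Let $V=L_q(\lambda)-L_Q(\lambda)$. Its diagonal part is $O(\delta)$ in $L^1$, and its off-diagonal part is $O(\delta)$ in $L^2$.

Let $N=N(\cdot,\lambda)$. Since $\tau$ has a simple zero at $\lambda_0$,

$$|N|+|\operatorname{adj}N|\lesssim\Delta+\langle x\rangle^{-1},\qquad |\det N|\asymp\Delta^2.$$

Write the eigenfunction as $N\phi$. Then $\phi$ is bounded and nonzero, and by Lemma 5,

$$\phi'=-ik\sigma_3\phi+N^{-1}VN\phi.$$

Integrate the first component from $+\infty$ and the second from $-\infty$, and divide by $\|\phi\|_\infty$. This gives

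$$1\lesssim\sup_x\int e^{-|x-z|\operatorname{Im}k}\,|V(z)|\Big(1+\frac1{\Delta^2\langle z\rangle^2}\Big)dz\lesssim\delta\big(\epsilon^{-1/2}+\Delta^{-2}\big).$$

So either $\Delta\lesssim\delta^{1/2}$, or $\epsilon\lesssim\delta^2$.

In the second case, $\|q\|^2-4\gamma+\epsilon=\|q\|^2-4\pi+5\epsilon\lesssim\delta$. Then (4.2) and Proposition 6 give

$$\Delta\lesssim\operatorname{dist}(Q,\mathcal O_\lambda)^2\lesssim\delta^2+\operatorname{dist}(q,\mathcal O_\lambda)^2\lesssim\delta\le\delta^{1/2}.\qquad∎$$

**Proposition 8.** *There is $\delta_1>0$ such that every $q$ in*
$$\mathcal U=\{q\in C_c^\infty:\|q-Q\|<\delta_1\}$$
*has an eigenvalue in $\mathcal D$.*

*Proof.* By Proposition 7, we can choose $\delta_1$ so that no $q\in L^2$ with $\|q-Q\|<\delta_1$ has an eigenvalue on the arc $\{\lambda\in\Lambda:\Delta=R_0\}$.

For compactly supported $q$, both $\psi^-$ and $a(\cdot;q)$ extend analytically to $\lambda\in\mathbb C\setminus\{0\}$. To the right of the support, $\psi_1^-=ae^{-ikx}$.

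For $\lambda\in i(0,\infty)$ the number $k$ is real. The formulas for $D|\psi_1|^2$ and $D|\psi_2|^2$ in the proof of Lemma 2, with $\gamma=\pi$, show that $|\psi_1|^2-|\psi_2|^2$ is constant. For $\psi^-$ this constant is $1$, so $|a|\ge1$ there.

Thus $a(\cdot;q)$ has no zero on $\partial\mathcal D$ for $q\in\mathcal U$. The set $\mathcal U$ is convex. Along a segment in $\mathcal U$ the supports stay in one interval, so $a$ is jointly continuous up to $\partial\mathcal D$. By the argument principle, all $q\in\mathcal U$ have the same number of eigenvalues in $\mathcal D$, counted as zeros of $a$ with multiplicity.

It remains to show that this number is positive. By Lemma 4, there is $\lambda_1$ in the interior of $\mathcal D$ with $\|Q_{\lambda_1}-Q\|<\delta_1$. The function $a(\cdot;Q_{\lambda_1})$ vanishes at $\lambda_1$ but not on the arc. Take $q_n\in C_c^\infty$ with $q_n\to Q_{\lambda_1}$ in $L^2$. For large $n$ we have $q_n\in\mathcal U$, and $q_n$ has an eigenvalue near $\lambda_1$ by Lemma 1 and Hurwitz's theorem. ∎

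## 7. Proof of stability

### 7.1. Stability in $L^2$

By symmetry we may assume $\|q(0)-Q\|<2\delta<\delta_1$. By density and (F1), we may also assume $q(0)\in C_c^\infty$.

Propositions 7 and 8 give an eigenvalue $\lambda\in\mathcal D$ of $q(0)$ with $\epsilon\lesssim\Delta\lesssim\delta^{1/2}$. By Lemma 1, it is an eigenvalue of $q(t)$ for every $t$. Proposition 6, conservation of mass and (4.2) give

$$\begin{aligned}
\operatorname{dist}(q(t),\mathcal O)^2&\lesssim\operatorname{dist}(q(t),\mathcal O_\lambda)^2+\|Q_\lambda-Q\|^2\\
&\lesssim\big(\|q(0)\|^2-4\pi+5\epsilon\big)+\Delta\lesssim\delta^{1/2}.
\end{aligned}$$

This proves part (a) for $X=L^2$.

### 7.2. Stability in $H^1$

Gradients are taken with respect to $(f,h)=\operatorname{Re}\int f\cdot\bar h$. Write the algebraic soliton as $e^{i\omega t}Q(x-ct)$.

We first find a conserved, phase invariant functional $\mathcal F$ of the form (2.3) with $\mathcal F'(Q)=0$. The gradients of mass and momentum at $Q$ are $2Q$ and $-2iQ_x$. So it suffices to find such a functional $R$ with

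$$R'(Q)\in\operatorname{span}_{\mathbb R}\{Q,iQ_x\}, \tag{7.1}$$

and then subtract multiples of mass and momentum.

For (2.2), take the Hamiltonian $R=\|q_x\|^2+\frac12\operatorname{Im}\int|q|^2\bar qq_x$. The equation reads $iq_t=\frac12R'(q)$, which gives (7.1).

For (2.1), take $R$ from (F2). Write the equation as $q_t=i\mathcal K(q)+i\omega q-cq_x$, where

$$\mathcal K(q)=\mathcal Jq_x+\nabla W(q),\qquad \mathcal J=-i(\sigma_3+c),$$
$$W(q)=-4\operatorname{Re}(q_1\bar q_{-1})+\tfrac12|q_1q_{-1}|^2-\tfrac\omega2|q|^2.$$

Then $\mathcal K(Q)=0$. Since $|c|<1$, the map $\mathcal J$ is invertible and skew-symmetric on $\mathbb C^2=\mathbb R^4$.

Conservation and invariance of $R$ give $(R'(q),i\mathcal K(q))=0$ for all $q\in H^\infty$. Differentiating at $Q$ shows that $f=iR'(Q)\in H^\infty$ solves

$$\mathcal Jf_x+\nabla^2W(Q)f=0.$$

For two solutions $f,h$ of this ODE, the real scalar product $\mathcal Jf\cdot h$ is constant. Hence the decaying solutions form an isotropic subspace of $\mathbb R^4$, which has dimension at most two. It contains the independent solutions $iQ$ and $Q_x$. This proves (7.1).

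Now let $z\in H^1$ with $\|z\|\le1$. Since $Q,Q_x\in L^\infty$ and $\|z\|_{L^6}^3\lesssim\|z\|^2\|z_x\|$,

$$\begin{aligned}
\big|\mathcal F(Q+z)-\mathcal F(Q)-\|z_x\|^2\big|&\lesssim\int\big(|z|^2+|z|^6+(|z|+|z|^3)|z_x|\big)\\
&\lesssim\|z\|^2+\|z\|\|z_x\|+\|z\|^2\|z_x\|^2.
\end{aligned} \tag{7.2}$$

Suppose $\operatorname{dist}_{H^1}(q(0),\mathcal O)\le\delta$. By (7.2) and conservation, $|\mathcal F(q(t))-\mathcal F(Q)|\lesssim\delta^2$ for all $t$. By Section 7.1, after a translation and a phase rotation we can write $q(t)=Q+z$ with $\|z\|\lesssim\delta^{1/4}$. For small $\delta$, (7.2) gives

$$\|z_x\|^2\lesssim\delta^2+\|z\|^2\lesssim\delta^{1/2}.$$

This completes the proof of part (a). ∎

## 8. The exponent 1/4 is optimal

We first move the eigenvalue by an amount of order $\delta^{1/2}$. We then adjust the velocity of the soliton so that it separates from the rest of the solution along a sequence of times.

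**Step 1: moving the eigenvalue.** Fix a nonzero $\chi\in C_c^\infty(-\infty,0)$ with $\chi\ge0$. Let $h_1=i\chi Q_1$, and let $h_{-1}=0$ in case (2.1).

Let $\varphi^-$ and $\varphi^+$ solve $\varphi'=L_{Q+\delta h}(\mu)\varphi$. Normalize $\varphi^-$ to equal the first column of $Ne^{-ik(\mu)x\sigma_3}$ to the left of $\operatorname{supp}h$, and $\varphi^+$ to equal the second column to the right of it. Then $F(\mu,\delta)=\det(\varphi^-,\varphi^+)$ is analytic near $(\lambda_0,0)$, and

$$F(\mu,0)=\tau^2=4\rho_0^{-2}(\mu-\lambda_0)^2+O(|\mu-\lambda_0|^3).$$

At $(\mu,\delta)=(\lambda_0,0)$ we have

$$\varphi^-=-\varphi^+=\frac{2i}{\langle Y\rangle}\big(e^{-ik_0x},-e^{ik_0x}\big),\qquad \partial_\delta L=i\rho_0\mathsf P(h_1).$$

Variation of constants gives

$$\partial_\delta F(\lambda_0,0)=\int\det\big((\partial_\delta L)\varphi^-,\varphi^+\big)\,dx=32i\rho_0^2\int\frac{\chi\,Y}{\langle Y\rangle^4}\,dx=-i\kappa,\qquad \kappa>0.$$

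Hence $\delta^{-1}F(\lambda_0+\delta^{1/2}\zeta,\delta)\to4\rho_0^{-2}\zeta^2-i\kappa$ locally uniformly as $\delta\downarrow0$. By Hurwitz's theorem, $F(\cdot,\delta)$ has a zero

$$\lambda=\lambda_0+\tfrac12\rho_0\sqrt{\kappa\delta}\,\big(e^{i\pi/4}+o(1)\big). \tag{8.1}$$

This zero lies in $\Lambda$, so it is an eigenvalue of $Q+\delta h$. Fix a small $\delta$ and write $\lambda=\rho e^{i\gamma/2}$.

**Step 2: removing and reinserting the soliton.** Let $q$ be the smooth solution with data $Q+\delta h$. Apply Lemma 3 with the eigenfunction $\psi=\Psi^-$ to obtain $\tilde q$ and $\tilde\psi$.

By (3.2), $\|\tilde q\|^2=\|q\|^2-4\gamma<4\gamma$. So, again by (3.2), $\tilde q$ has no eigenvalue of the form $\lambda_\varrho=\varrho e^{i\gamma/2}$ with $\varrho>0$.

Let $\tilde\Psi^\pm$ be the solutions of Lemma 1 for $\tilde q$. They are independent at $\lambda$, so $\tilde\psi=c_-\tilde\Psi^-(\lambda)+c_+\tilde\Psi^+(\lambda)$. Both constants are nonzero, because $|\tilde\psi|\to\infty$ at both ends. Put

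$$\psi^\varrho=c_-\tilde\Psi^-(\lambda_\varrho)+c_+\tilde\Psi^+(\lambda_\varrho),$$

and let $q^\varrho$ be the transform of $\tilde q$ by $\psi^\varrho$. It is a smooth solution, and $q^\rho=q$ by Lemma 3(3).

As $\varrho\to\rho$, Lemma 1 gives $q^\varrho(0)\to q(0)$ pointwise. By (3.1),

$$\|q^\varrho\|^2\le\|\tilde q\|^2+4\gamma=\|q\|^2,$$

so the convergence holds in $L^2$. By Lemma 3(1), $q^\varrho(0)$ stays bounded in $H^2$, so the convergence also holds in $H^1$. Therefore, for all $\varrho$ in some open interval $I$ containing $\rho$,

$$\|q^\varrho(0)-Q\|_{H^1}\lesssim\delta,\qquad \lambda_\varrho\in\mathcal D,\qquad |\lambda_\varrho-\lambda_0|\gtrsim\delta^{1/2}. \tag{8.2}$$

**Step 3: choosing the velocity.** Let $c(\varrho)=-\operatorname{Im}\Omega(\lambda_\varrho)/\operatorname{Im}k(\lambda_\varrho)$. Explicitly,

$$c(\varrho)=\frac{1-\varrho^4}{1+\varrho^4}\quad\text{for (2.1)},\qquad c(\varrho)=-4\varrho^2\cos\gamma\quad\text{for (2.2)}.$$

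In both cases $c(\varrho)$ is injective.

For $n\in\mathbb N$, push the measure $|\tilde q(n,x)|^2dx$ forward under $x\mapsto x/n$. Along a subsequence $t_n\to\infty$, these measures converge vaguely to a finite measure. That measure has at most countably many atoms, so we can fix $\varrho\in I$ such that $c=c(\varrho)$ is not an atom. Then

$$\tilde q(t_n,\cdot+ct_n)\to0\quad\text{in }L^2_{\rm loc}. \tag{8.3}$$

**Step 4: the local limit.** Let $k=k(\lambda_\varrho)$. By Lemma 1 and conservation of mass, the matrix $(n^-,n^+)$ of $\tilde q(t)$ at $\lambda_\varrho$ is bounded uniformly in $(t,x)$. Its determinant is a nonzero constant. Hence

$$|\psi^\varrho(t,x+ct)|\asymp\cosh(x\operatorname{Im}k), \tag{8.4}$$

with constants that may depend on $\delta$ and $\varrho$ but not on $(t,x)$.

Pass to a subsequence along which $\psi^\varrho(t_n,ct_n)$ converges. By (8.3) and Gronwall's inequality,

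$$\psi^\varrho(t_n,x+ct_n)\to\psi^\infty(x)=(c_1e^{-ikx},c_2e^{ikx})$$

locally uniformly. By (8.4), $c_1c_2\ne0$.

Consequently $q_j^\varrho(t_n,\cdot+ct_n)\to-2i\varrho^jg^{-j}b$ in $L^2_{\rm loc}$, where $g$ and $b$ are formed from $\psi^\infty$. This limit is the function $S_j$ formed from $(-\bar\psi_2^\infty,\bar\psi_1^\infty)$, for which $w=(\bar c_2/\bar c_1)e^{-2i\bar kx}$. By (3.3), the limit is an element $Q_*$ of $\mathcal O_{\lambda_\varrho}$. Since the mass is bounded, the convergence is also weak in $L^2$.

Every sequence in $\mathcal O$ has a subsequence that converges weakly to an element of $\mathcal O\cup\{0\}$. Weak lower semicontinuity of the norm, (4.2) and (8.2) therefore give

$$\liminf_{n\to\infty}\operatorname{dist}(q^\varrho(t_n),\mathcal O)\ge\min\big\{\operatorname{dist}(Q_*,\mathcal O),\|Q_*\|\big\}\gtrsim\delta^{1/4}.$$

Together with (8.2), this proves part (b), after replacing $\delta$ by a fixed multiple of itself. ∎
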